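\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{defn}{Definition}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\def\ZZ{\mathbb Z}
\def\RR{\mathbb R}
\def\CC{\mathbb C}
\def\bcp{\mathbb{CP}}
\def\cpb{\overline{\mathbb{CP}^2}}
\def\ro{\mathring{r}}
\def\fs{\mathfrak s}
\def\ft{\mathfrak t}

\begin{document}

\title{Einstein Metrics and Normalized Ricci Flows on Irreducible Four-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Seiberg-Witten theory provides many $4$-manifolds with finite fundamental group which satisfy the strict Hitchin-Thorpe inequality and carry no Einstein metric. The known examples are connected sums. We construct irreducible ones. For example, we find infinitely many Einstein $4$-manifolds with fundamental group $\ZZ_2$, each homeomorphic to infinitely many irreducible smooth manifolds which admit no Einstein metric and no non-singular solution of the normalized Ricci flow. Both the obstruction and the irreducibility come from the Real monopole equations on a double cover.

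Irreducible examples are also obtained for every finite fundamental group of the form $G\rtimes\ZZ_2$.
\end{abstract}

\section{Introduction}

The Einstein metrics on a closed oriented smooth $4$-manifold $M$ are the stationary points of the normalized Ricci flow
\[
\frac{\partial}{\partial t}g=-2Ric_g+\frac12\,\overline{s}_g\,g,
\]
where $\overline s_g$ is the average of the scalar curvature $s_g$. A wider class of solutions was singled out by Hamilton \cite{ham} and enlarged by Ishida \cite{ish}.

\begin{defn}
A solution $g(t)$ defined for all $t\ge0$ is non-singular if its curvature tensor is uniformly bounded, and quasi-non-singular if its scalar curvature is uniformly bounded.
\end{defn}

We write $\chi$ and $\tau$ for the Euler characteristic and the signature, and put
\[
c_1^2(M)=(2\chi+3\tau)(M),\qquad \chi_h(M)=\tfrac14(\chi+\tau)(M).
\]
The Yamabe invariant ${\mathcal Y}(M)$ is the supremum of the Yamabe constants of the conformal classes on $M$.

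An Einstein manifold satisfies the Hitchin-Thorpe inequality $2\chi\ge3|\tau|$, and the case of equality is classified \cite{hit}. In the range $2\chi>3|\tau|$, the first simply connected manifolds without Einstein metrics were found by LeBrun \cite{leb96,leb01}, who blew up surfaces of general type. Kotschick \cite{kot98} showed that such a manifold can be homeomorphic to an Einstein manifold; see also \cite{bk}. Spin examples were obtained from connected sums of manifolds with $b^+>0$ \cite{il,kot04}. Ishida \cite{ish} extended the obstructions to the Ricci flow. Finite cyclic fundamental groups were treated by \c{S}uvaina \cite{suv} and by Ishida and \c{S}uvaina \cite{is}. A recent survey is \cite{leb26}.

In each of these constructions, the obstruction is created by a connected sum. Kotschick \cite{kot04} drew attention to this link between the Seiberg-Witten obstructions and reducibility.

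\begin{defn}
A closed smooth $4$-manifold is irreducible if, whenever it is written as a smooth connected sum of two manifolds, one of them is a homotopy sphere.
\end{defn}

Does every irreducible $4$-manifold with finite fundamental group and $2\chi>3|\tau|$ admit an Einstein metric? The hypothesis on the group is there because large fundamental groups produce obstructions of another kind, even on aspherical manifolds \cite{dic}. Irreducible manifolds with finite fundamental group are plentiful; for the group $\ZZ_2$ see \cite{bss,am}. To our knowledge, however, none of those with $2\chi>3|\tau|$ has been shown to carry no Einstein metric. Our first result answers the question negatively, even for manifolds which are homeomorphic to Einstein manifolds.

\begin{main}\label{main-A}
For every sufficiently large integer $x$ there are closed oriented smooth $4$-manifolds $H_x,Z_{x,1},Z_{x,2},\dots$ with fundamental group $\ZZ_2$ such that:
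\begin{itemize}
\item[1.] They are all homeomorphic, with $\chi_h=x$ and $2\chi-3|\tau|=2x-3$, and they are pairwise non-diffeomorphic.
\item[2.] They are all irreducible.
\item[3.] $H_x$ admits an Einstein metric.
\item[4.] ${\mathcal Y}(Z_{x,n})<0$, and the normalized Ricci flow on $Z_{x,n}$ has no quasi-non-singular solution. In particular, $Z_{x,n}$ admits no Einstein metric.
\end{itemize}
\end{main}

The construction fills a sector of the geography. Let $Y_2$ be a smooth rational homology $4$-sphere with fundamental group $\ZZ_2$.

\begin{main}\label{main-B}
There is a constant $x_0$ with the following property. For all integers $x\ge x_0$ and $0<y\le2x$, the topological manifold
\[
Y_2\,\#\,(2x-1)\bcp^2\,\#\,(10x-y-1)\cpb ,
\]
for which $2\chi-3|\tau|=y$, has infinitely many distinct irreducible smooth structures with negative Yamabe invariant, no Einstein metric, and no quasi-non-singular solution of the normalized Ricci flow.
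\end{main}

Two ideas are taken from \cite{is}. The first is to place the obstruction on the quotient of a free action, where gauge theory can be effective even if the usual invariants of the cover vanish. The second, which goes back to LeBrun, is that a blow-up lowers $c_1^2$ without weakening the curvature estimates.

Our task is to destroy the $\cpb$ summands while keeping the estimates. For this we use the Real monopole equations of Tian-Wang \cite{tw} and Nakamura \cite{nak}, and the integer degree which Miyazawa \cite{miy} and Baraglia \cite{bar} extract from them. We find tori which meet the exceptional spheres once. Knot surgery on these tori preserves the set of basic classes, but it multiplies their degrees by a factor which depends on the signs of the exceptional classes. No manifold with a non-trivial simply connected summand behaves in this way.

Other finite groups are considered in Section \ref{related}. The simply connected case of the question is not settled here.

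\section{Obstructions from the Real monopole equations}\label{sec-obs}

We recall the setting of \cite[Section 2]{miy} and \cite[Section 2]{bar}. Let $\iota$ be an orientation-preserving involution of a closed connected $4$-manifold $X$, whose fixed set is empty or a surface. A superscript $-\iota$ denotes the $(-1)$-eigenspace of $\iota^*$. We assume that $b_1(X)^{-\iota}=0$.

A \emph{Real structure} $\fs$ will mean a spin$^c$ structure together with an antilinear involutive lift of $\iota$ to the spinor bundles, compatible with the metric and with Clifford multiplication. For an invariant metric, the part of the monopole map which is fixed by this lift defines the Real Bauer-Furuta invariant. We forget its remaining symmetry. It is then an element, defined up to sign and independent of the metric, of the stable homotopy group of spheres in dimension
\begin{equation}\label{stem}
\tfrac18\big(c_1(\fs)^2-\tau(X)\big)-b^+(X)^{-\iota}.
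\end{equation}

\begin{defn}
If (\ref{stem}) is zero, $\deg(X,\fs)$ is the absolute value of this integer. Otherwise $\deg(X,\fs)=0$. We call $\fs$ basic if $\deg(X,\fs)\ne0$.
\end{defn}

If $\fs$ is basic, the unperturbed Seiberg-Witten equations have a solution for every invariant metric, since a monopole map without zeros has trivial invariant.

Usually $\iota$ will be free, and we then work on $M=X/\iota$. The cover is given by a non-zero class $\ell\in H^1(M;\ZZ_2)$, which defines local systems $\ZZ_\ell$ and $\RR_\ell$. We speak of Real structures on $M$ and write $\deg(M,\fs)$. If Real structures exist, their isomorphism classes form a torsor over $H^2(M;\ZZ_\ell)$. The first Chern class gives a class
\[
c(\fs)\in H^2(M;\RR_\ell)=H^2(X;\RR)^{-\iota},\qquad c(\fs+a)=c(\fs)+2a ,
\]
which is called a \emph{basic class} if $\fs$ is basic. Products of such classes are evaluated on $M$, so they are half of the products on $X$.

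The next estimates are due to LeBrun \cite{leb01,lebcvx} for ordinary monopole classes. Twisted and equivariant versions of his estimates were used in \cite{imn,sung}. We repeat his argument in order to check that it only involves invariant metrics.

\begin{prop}\label{estimate}
Suppose that $K+E$ and $K-E$ are basic classes of $M$, and that $\beta=K^2>0$. Then every metric on $M$ satisfies
\begin{equation}\label{est}
\int_M\min(s,0)^2\,d\mu\ge32\pi^2\beta,\qquad
\frac1{4\pi^2}\int_M\Big(2|W^+|^2+\frac{s^2}{24}\Big)d\mu\ge\frac23\,\beta .
\end{equation}
\end{prop}

\begin{proof}
Fix a metric $g$, and denote self-dual harmonic parts by a superscript $+$. The average of the two numbers $((K\pm E)^+)^2$ is $(K^+)^2+(E^+)^2\ge\beta$. Hence some basic class $c$ has $(c^+)^2\ge\beta$.

Let $f$ be a positive smooth function on $M$. We solve the Real equations for the lift of $f^{-2}g$ and rescale the spinor. This gives a solution, with respect to $g$, of
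\[
D_A\Phi=0,\qquad F_A^+=if\sigma(\Phi),\qquad\text{where } |\sigma(\Phi)|^2=|\Phi|^4/8 .
\]
All pointwise norms descend to $M$. The Weitzenb\"ock formula reads
\begin{equation}\label{weitz}
0=2d^*d|\Phi|^2+4|\nabla_A\Phi|^2+s|\Phi|^2+f|\Phi|^4 ,
\end{equation}
and Chern-Weil theory gives
\begin{equation}\label{cw}
\int_M f^2|\Phi|^4=8\int_M|F_A^+|^2\ge32\pi^2(c^+)^2 .
\end{equation}
For $f=1$, integrating (\ref{weitz}) and applying the Cauchy-Schwarz inequality proves the first estimate.

The self-dual form $\psi=2\sqrt2\,\sigma(\Phi)$ satisfies $|\psi|=|\Phi|^2$ and $|\nabla\psi|^2\le4|\Phi|^2|\nabla_A\Phi|^2$. The Weitzenb\"ock formula for $2$-forms gives
\[
\int_M|\nabla\psi|^2\ge-\int_M\Big(\frac{2\sqrt6}3|W^+|+\frac s3\Big)|\psi|^2 .
\]
Multiplying (\ref{weitz}) by $|\Phi|^2$ and integrating, we obtain
\[
\int_M f|\psi|^3\le\frac23\int_M\big(\sqrt6|W^+|-s\big)|\psi|^2 .
\]
Choose $f$ with $f^2\ge\sqrt6|W^+|+|s|$. By H\"older's inequality,
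\[
\int f^2|\psi|^2\le\Big(\int f|\psi|^3\Big)^{2/3}\Big(\int f^4\Big)^{1/3}
\le\Big(\frac23\int f^2|\psi|^2\Big)^{2/3}\Big(\int f^4\Big)^{1/3}.
\]
Together with (\ref{cw}) this gives $\int f^4\ge72\pi^2\beta$. Now let $f^2$ converge uniformly to $\sqrt6|W^+|+|s|$, and use
$(\sqrt6|W^+|+|s|)^2\le27\,(2|W^+|^2+s^2/24)$.
\end{proof}

To pass to the Ricci flow we need the following lemma. Here $\ro$ is the trace-free Ricci tensor.

\begin{lem}[\cite{fzz,ish}]\label{fzz}
Let $g(t)$ be a quasi-non-singular solution on a closed $4$-manifold $M$. If $\min_Ms_{g(t)}$ is bounded above by a negative constant, then
$\int_0^\infty\!\int_M|\ro|^2d\mu\,dt<\infty$.
\end{lem}

\begin{cor}\label{obstruction}
In the situation of Proposition \ref{estimate}, ${\mathcal Y}(M)\le-4\pi\sqrt{2\beta}$. If moreover $c_1^2(M)<\frac23\beta$, then $M$ admits no quasi-non-singular solution, and hence no Einstein metric.
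\end{cor}

\begin{proof}
By (\ref{est}), a metric of volume $V$ has $\min s\le-4\pi\sqrt{2\beta/V}$. Applied to Yamabe metrics, this bounds ${\mathcal Y}(M)$. Since the flow preserves volume, it also shows that Lemma \ref{fzz} applies to every quasi-non-singular solution. On the other hand, the formula
\[
c_1^2(M)=\frac1{4\pi^2}\int_M\Big(2|W^+|^2+\frac{s^2}{24}-\frac{|\ro|^2}2\Big)d\mu
\]
and (\ref{est}) give $\int_M|\ro|^2d\mu\ge8\pi^2\big(\frac23\beta-c_1^2(M)\big)>0$ for every metric. This is incompatible with the conclusion of the lemma.
\end{proof}

\section{Surgery formulas for the degree}\label{sec-glue}

We use two results of Miyazawa. The first is his gluing theorem, which does not require the involution to have fixed points.

\begin{thm}[{\cite[Section 2.3]{miy}}]\label{gluing}
Let $X=X_0\cup_YX_1$ be an invariant decomposition, with $X$, $X_0$, $X_1/\iota$ and $Y/\iota$ connected. Assume that $b_1^{-\iota}$ vanishes for $X,X_0,X_1$ and $Y$. Then the Real Bauer-Furuta invariant of $(X,\fs)$ is the Spanier-Whitehead pairing of the relative invariants of $X_0$ and $X_1$. These are stable maps from spheres to the Real Floer homotopy types of $Y$ and $-Y$.
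\end{thm}

In our applications $Y$ has an invariant metric with $s\ge0$ for which the Dirac operator of the Real flat connection is invertible. The only critical point is then the reducible one, and it is non-degenerate. Hence the Floer homotopy type is a sphere, as in \cite{man}, and the relative invariants lie in stable homotopy groups of spheres. We define $\deg(X_i,\fs)$ as before, putting it equal to zero outside dimension zero. The stable groups vanish in negative dimensions, so Theorem \ref{gluing} gives
\begin{equation}\label{product}
\deg(X,\fs)=\deg(X_0,\fs)\,\deg(X_1,\fs).
\end{equation}

Moreover, a Real structure on $X$ amounts to a pair of Real structures on $X_0$ and $X_1$ which are isomorphic over $Y$. Indeed, $b_1(Y)^{-\iota}=0$ implies that each Real gauge transformation of $Y$ is homotopic to $\pm1$, and so it extends.

For the rest of this section, $M$ and $M_i$ denote closed manifolds with $\ell\ne0$ and $H^1(\,\cdot\,;\RR_\ell)=0$. We begin with connected sums; compare \cite{miy,bar}.

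\begin{lem}\label{blowup}
Let $B$ be a closed simply connected $4$-manifold. The Real structures on $M\#B$ are the sums $\fs\#\fs_B$, where $\fs$ is a Real structure on $M$ and $\fs_B$ is a spin$^c$ structure on $B$. If $b^+(B)=0$ and $c_1(\fs_B)^2=-b_2(B)$, then $\deg(M\#B,\fs\#\fs_B)=\deg(M,\fs)$. In all other cases the degree is zero.
\end{lem}

\begin{proof}
Cut the cover along the two lifts of the neck. The piece $X_1$ consists of two copies of $B$ minus a ball, exchanged by $\iota$. Real structures and Real configurations on $X_1$ are ordinary ones on a single copy. Its invariant is therefore the usual Bauer-Furuta map of $B$ \cite{bf,man},
\[
(\CC^{p+d}\oplus\RR^q)^+\longrightarrow(\CC^p\oplus\RR^{q+b^+(B)})^+,\qquad 8d=c_1(\fs_B)^2-\tau(B).
\]
This map is $S^1$-equivariant, and on the fixed sets it is induced by a linear injection.

Only the case $2d=b^+(B)$ contributes. If both numbers vanish, the degree equals the degree on the fixed sets \cite[Chapter II]{td}, which is $\pm1$. If they are positive, choose a fixed point of the target which is not in the image of the fixed set. The circle acts freely near its preimage, so the map can be made transverse to it equivariantly. The preimage is then a finite set with a free circle action, and so it is empty. The lemma follows from (\ref{product}), applied to $B$ and to $S^4$.
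\end{proof}

Let $\gamma_i\subset M_i$, $i=1,2$, be embedded loops with $\ell(\gamma_i)=1$. A \emph{circle sum} $M_1\#_\gamma M_2$ is formed by deleting neighborhoods $S^1\times D^3$ of the loops and identifying the boundaries. The numbers $\chi$ and $\tau$ are additive under this operation.

\begin{lem}\label{circle}
Suppose that $M_1$ and $M_2$ admit Real structures. Then $H^2(M_1\#_\gamma M_2;\RR_\ell)$ is the orthogonal sum of the spaces $H^2(M_i;\RR_\ell)$, and the Real structures on $M_1\#_\gamma M_2$ correspond to pairs $(\fs_1,\fs_2)$. The classes $c(\fs_i)$ add, and the degrees multiply.
\end{lem}

\begin{proof}
Both $S^1\times D^3$ and $S^1\times S^2$ are acyclic over $\RR_\ell$, and both have $H^2(\,\cdot\,;\ZZ_\ell)=0$. In particular each carries exactly one Real structure. This proves all the assertions except the last.

The product metric on $S^1\times S^2$ has $s>0$, so (\ref{product}) applies. On $S^1\times S^3$ with the product metric, the only Real solution is reducible and its linearization is invertible. Thus $S^1\times S^3$ has degree $1$, and by (\ref{product}) so does $S^1\times D^3$. Deleting a neighborhood of $\gamma_i$ therefore preserves the degree. One more application of (\ref{product}) completes the proof.
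\end{proof}

We turn to knot surgery \cite{fs98}. Let $J$ be the $(-2,3,7)$-pretzel knot. It has determinant $1$, and $18$-surgery on it is a lens space \cite{fs80}. Let $N_J$ be the product of $S^1$ with the exterior of $J$, and let $N_0\cong T^2\times D^2$ be the corresponding manifold for the unknot. We identify their boundaries using the basis formed by the circle factor $\theta$, the meridian $\mu$ and the longitude $\lambda$. On both manifolds we define $\ell$ by $\ell(\mu)=1$ and $\ell(\theta)=0$.

The second result of Miyazawa is a computation for twist-roll spun knots. We combine it with a surgery description due to Hughes, Kim and Miller.

\begin{thm}[\cite{miy,hkm}]\label{spun}
For even $p$, let $S_p\subset S^4$ be the $p$-twist $1$-roll spin of $J$.
\begin{itemize}
\item[1.] The pair $(S^4,S_p)$ is obtained from an unknotted pair $(S^4,S^2)$ by replacing a copy of $N_0$ in $S^4\setminus S^2$ with $N_J$. The double branched cover restricts to the cover defined by $\ell$ \cite[Proposition 2.1]{hkm}.
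\item[2.] The sphere $S_{18}$ is unknotted (Teragaito; see \cite[proof of Corollary 1.2]{hkm}).
\item[3.] The double branched cover of $S_0$ is a homotopy sphere, and its unique Real structure has degree $3$. For the unknot the degree is $1$ \cite{miy}.
\end{itemize}
\end{thm}

In \cite{miy} the degree varies with the amount of twisting. We reinterpret this as a dependence on the Real structure.

\begin{prop}\label{knot}
There are exactly two Real structures on $N_0$, and they can be labelled $\ft_1,\ft_3$ so that the following holds. Let $N_0\subset M$ be an embedding compatible with $\ell$, and let $M_J$ be the result of replacing $N_0$ with $N_J$. Then there are an isometry $H^2(M_J;\RR_\ell)\cong H^2(M;\RR_\ell)$ and a bijection $\fs\mapsto\fs_J$ of Real structures such that $c(\fs_J)=c(\fs)$ and
\[
\deg(M_J,\fs_J)=
\begin{cases}
\deg(M,\fs)&\text{if }\fs|_{N_0}=\ft_1,\\
3\deg(M,\fs)&\text{if }\fs|_{N_0}=\ft_3.
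\end{cases}
\]
\end{prop}

\begin{proof}
There is a standard degree one map $N_J\to N_0$ which is the identity on the boundary. Since $\det J=1$, it induces an isomorphism on cohomology over $\ZZ_\ell$. Hence
\[
H^2(N_J;\ZZ_\ell)\cong H^2(N_0;\ZZ_\ell)\cong H^2(T^2;\ZZ_\ell)\cong\ZZ_2 ,
\]
and the first two groups inject into $H^2(T^3;\ZZ_\ell)$ with the same image.

Choose spin structures on $N_0$ and $N_J$ which agree on the boundary. Choose also circle-valued functions $u$ which agree on the boundary and whose classes reduce to $\ell$. On each double cover, $u$ has a square root which changes sign under $\iota$. Compose the natural lift of $\iota$ to the spinors with the quaternionic structure and with multiplication by $u^{1/2}$. The result is antilinear and has square $1$. We have thus found Real structures on $N_0$ and $N_J$ which agree on the boundary.

It follows that each of $N_0$ and $N_J$ has two Real structures, and that these restrict to the same two distinct structures on $T^3$. This defines $\fs_J$. The isometry, and the equality $c(\fs_J)=c(\fs)$, follow because $N_0$, $N_J$ and $T^3$ are acyclic over $\RR_\ell$. For the same reason the cohomological hypotheses of Theorem \ref{gluing} hold.

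Fix a flat metric on $T^3$. For either of the two structures, the Real flat connection extends flatly over the cover of $T^2\times D^2$. Spinors therefore have holonomy $-1$ around $\lambda=\partial D^2$. A harmonic spinor on a flat torus is parallel, so the Dirac operator is invertible and (\ref{product}) applies. It remains to find the numbers $\deg(N_0,\ft)$ and $\deg(N_J,\ft)$.

We apply (\ref{product}) to the double branched covers in Theorem \ref{spun}, before and after the surgery. For $p=0$, let $\ft$ be the structure induced on $N_0$, and let $z$ be the degree of the complementary piece. Then
\[
z\deg(N_0,\ft)=1,\qquad z\deg(N_J,\ft)=3 .
\]
Hence $\deg(N_0,\ft)=1$ and $\deg(N_J,\ft)=3$. For $p=18$ we obtain in the same way a structure $\ft'$ with $\deg(N_0,\ft')=\deg(N_J,\ft')=1$. Necessarily $\ft'\ne\ft$, and we put $\ft_1=\ft'$ and $\ft_3=\ft$.
\end{proof}

\section{Complex surfaces with free anti-holomorphic involutions}\label{sec-blocks}

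Our manifolds are assembled from the following pieces.

\begin{defn}
A block is a quotient $M=X/\iota$, with the class $\ell$ of this cover, where:
\begin{itemize}
\item $X$ is a compact complex surface with finite fundamental group and with $\chi_h(X)$ even;
\item $X$ is a K3 surface or has ample canonical bundle;
\item $\iota$ is a free anti-holomorphic involution, which preserves each of two disjoint smoothly embedded spheres of self-intersection $-2$.
\end{itemize}
\end{defn}

A block therefore contains two disjoint real projective planes with normal Euler number $-1$, and $\ell$ is non-zero on both.

The value of the degree in the next lemma is known for involutions with fixed points \cite{bar,jt}. We need the free case, and also the complete list of basic structures.

\begin{lem}\label{kahler}
The basic structures of a block $M$ are the canonical structure and its conjugate, and they have degree $2$. Their classes $\pm K$ satisfy $K^2=c_1^2(M)$. If $X$ is a K3 surface, the two structures coincide and $K=0$. Otherwise $K^2>0$.
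\end{lem}

\begin{proof}
By the existence and uniqueness theorems of Aubin and Yau \cite{aub,yau}, $X$ has an invariant K\"ahler-Einstein metric, with $\iota^*\omega=-\omega$. Since $\iota^*$ exchanges $H^{2,0}$ and $H^{0,2}$, we have $b^+(X)^{-\iota}=p_g+1=\chi_h(X)$. So (\ref{stem}) vanishes exactly when $c_1(\fs)^2=c_1^2(X)$. As $b_1(X)=0$, a Real structure is determined up to isomorphism by its spin$^c$ structure \cite[Section 2.1]{miy}.

The map $\alpha\mapsto\overline{\iota^*\alpha}$ on $\Lambda^{0,*}$ makes the canonical spin$^c$ structure Real. Perturb the equations by a large multiple of $\omega$. By \cite{tau}, the solutions in Coulomb gauge form one transversally cut out circle $\{(A_0,z\Phi_0):|z|=1\}$, where $\Phi_0$ is a positive constant section of $\Lambda^{0,0}$. The Real involution acts by $z\mapsto\bar z$. There are thus two Real solutions, and both are non-degenerate. They are exchanged by $\Phi\mapsto-\Phi$, so their signs differ by the parity of the real Dirac index. This index is $\chi_h(X)$, which is even. Hence the degree is $2$. The same argument applies to the conjugate complex structure.

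Conversely, let $\fs$ be basic, and take an unperturbed solution for the K\"ahler-Einstein metric. The maximum principle in (\ref{weitz}) gives $|\Phi|^2\le|s|$. Computing on $X$, we find
\[
32\pi^2c_1^2(X)\le32\pi^2(c_1(\fs)^+)^2\le\int_X|\Phi|^4\le\int_Xs^2=32\pi^2c_1^2(X).
\]
For a K3 surface we get $c_1(\fs)^+=0$, and then $c_1(\fs)^2=0$ gives $c_1(\fs)=0$. In the other case $|\Phi|^2=|s|\ne0$, and $\Phi$ is parallel by (\ref{weitz}). Then $\fs$ is the canonical structure of a parallel complex structure compatible with the orientation. Since $s\neq0$, all parallel self-dual forms are multiples of $\omega$. This complex structure is therefore the given one or its conjugate.
\end{proof}

\begin{prop}\label{blocks}
There are blocks $V'$, $V''$ and $V_m$, $m\ge2$, with fundamental group $\ZZ_2$, whose invariants $(\chi_h,c_1^2)$ are $(1,0)$, $(2,1)$ and $(x_m,\beta_m)$ respectively, where
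\[
x_m=\tfrac12(15m^3-24m^2+11m),\qquad\beta_m=48m(m-1)^2 .
\]
\end{prop}

\begin{proof}
Let $S\subset\bcp^3$ be a smooth real surface of degree $d$ with two distinct real points $p_1,p_2$, and let $m\ge2$. Let $f_0$ be the sum of the squares of a basis of the real forms of degree $m$ which vanish at both points. On the real locus of $S$ it has a non-degenerate minimum, of value zero, at each $p_i$. Choose a real form $f$ close to $f_0$ which is positive on $\RR^4\setminus\{0\}$ and cuts out a smooth curve on $S$.

Let $X\to S$ be the double cover $w^2=-f$. It is simply connected, because $S$ is simply connected and the branch curve is smooth and ample. Complex conjugation acts freely on $X$, because $f$ is positive at real points.

By the Morse lemma with parameters, $X$ is given near $p_i$ by
\begin{equation}\label{node}
u^2+v^2+w^2=-\varepsilon_i
\end{equation}
in holomorphic coordinates compatible with conjugation. The size of the chart is fixed, and $\varepsilon_i>0$ is small. The purely imaginary solutions form an invariant sphere. It is the vanishing cycle of a node, so its self-intersection is $-2$.

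The canonical bundle of $X$ is the pull-back of ${\mathcal O}(d+m-4)$, and
\[
c_1^2(X)=2d(d+m-4)^2,\qquad\chi_h(X)=\tfrac13d(d^2-6d+11)+\tfrac12dm(d+m-4).
\]
For $(d,m)=(1,3)$ we get a K3 surface. For $(d,m)=(1,4)$ we get $(\chi_h,c_1^2)=(4,2)$. For $d=3m$ we get $(2x_m,2\beta_m)$, and $x_m$ is an integer. Passing to the quotient halves these numbers.
\end{proof}

The Einstein manifolds of Theorem \ref{main-A} are quotients of Horikawa surfaces.

\begin{prop}\label{horikawa}
For every $x\ge3$ there is an irreducible Einstein $4$-manifold $H_x$ with fundamental group $\ZZ_2$ and $(\chi_h,c_1^2)=(x,2x-3)$. Its intersection form is odd, and its universal cover is not spin.
\end{prop}

\begin{proof}
Take the Hirzebruch surface $\mathbb F_1$ with its standard real structure, negative section $C$ and fiber $F$. The bundle $L=3C+(x+2)F$ is very ample. Perturb the sum of the squares of a real basis of $H^0(L)$ to a real section $f$ of $2L$ which is positive at real points and has smooth zero set. As above, the double cover $X=\{w^2=-f\}$ is simply connected, and conjugation acts freely on it.

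The canonical bundle of $X$ is the pull-back of the ample class $C+(x-1)F$. One computes $c_1^2(X)=4x-6$ and $\chi_h(X)=2x$. The K\"ahler-Einstein metric with $Ric=-g$ is unique, so it descends to the quotient $H_x$.

The signature $\tau(H_x)=-6x-3$ is odd. Hence the form of $H_x$ is odd, and $X$ is not spin. Finally, $X$ is irreducible, being a simply connected minimal K\"ahler surface with $b^+>1$ \cite{kot97}. In a splitting of $H_x$ one summand is simply connected, and it occurs twice as a summand of $X$. It must be a homotopy sphere.
\end{proof}

Homeomorphisms will be provided by the following classification.

\begin{thm}[{\cite[Theorem C]{hk}}]\label{hk}
Two closed oriented smooth $4$-manifolds with fundamental group $\ZZ_2$ and non-spin universal covers are homeomorphic if their intersection forms are isomorphic.
\end{thm}

\section{Proofs of Theorems \ref{main-A} and \ref{main-B}}\label{sec-proofs}

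We first construct the tori. Let $D_1,D_2$ be two copies of the oriented disk bundle over $\mathbb{RP}^2$ with normal Euler number $-1$, each with its non-zero class $\ell$.

\begin{lem}\label{torus}
There is a circle sum $D_1\#_\gamma D_2$, along interior loops, such that
\[
P=(D_1\#_\gamma D_2)\,\#\,2\cpb
\]
contains an embedded torus $T$ with the following properties: $T^2=0$, $\ell|_T\ne0$, and $T$ meets each of the two exceptional spheres transversally in one point. Moreover $\pi_1(P\setminus T)=\pi_1(P)=\ZZ_2$.
\end{lem}

\begin{proof}
In $D_i$, form the connected sum of the zero section with a standard $\mathbb{RP}^2\subset S^4$ of normal Euler number $+2$. The result is a Klein bottle of normal Euler number $+1$. Let $\gamma_i$ be the simple closed curve on it which passes once through each cross-cap. This curve is two-sided, its complement is an annulus, and $\ell(\gamma_i)=1$.

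Near $\gamma_i$ the Klein bottle is $S^1\times D^1\subset S^1\times D^3$. Deleting this neighborhood leaves an annulus $A_i$. Since the closed surface was non-orientable, $A_i$ can be oriented so that both of its boundary circles run in the positive $S^1$-direction.

Form the circle sum using the identity of $S^1$ and a reflection of $S^2$ which fixes $\partial D^1$. Then $T_0=A_1\cup(-A_2)$ is an oriented torus, and $\ell|_{T_0}\ne0$. To compute its self-intersection, take a constant normal field along $S^1\times D^1$ which is fixed by the reflection, and extend it generically over each Klein bottle. The two fields fit together on $T_0$. The sign of a zero depends only on the ambient orientation, so $T_0^2=1+1=2$.

Blow up two points of $T_0$, and let $T$ be its proper transform. By van Kampen's theorem, $\pi_1(P)=\ZZ_2$. A meridian of $T$ bounds a disk in an exceptional sphere, so deleting $T$ does not change the group.
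\end{proof}

Fix a neighborhood $T\times D^2$, and a basis $a,b$ of $H_1(T)$ with $\ell(a)=1$ and $\ell(b)=0$. For $n\ge1$, take $n$ parallel copies $T\times\{q_j\}$, with meridians $\lambda_j$. Identify small neighborhoods of them with $N_0$, by maps which differ by translations in $D^2$, so that
\[
\mu=a,\qquad\lambda=\lambda_j,\qquad\theta=b\lambda_j .
\]
The sign of $b$ is chosen so that orientations are preserved. Let $P_n$ be the result of replacing each of these copies of $N_0$ with $N_J$.

\begin{lem}\label{group}
The degree one map $P_n\to P$ is an isomorphism on fundamental groups. Moreover, $P_n$ contains a closed oriented surface of self-intersection $-1$ on which $\ell$ vanishes.
\end{lem}

\begin{proof}
By Lemma \ref{torus}, the group of $P\setminus(T\times D^2)$ is generated by $a$, and $a^2=b=1$ in it. Hence $\pi_1(P_n)$ is generated by the images $G_j$ of the $n$ knot groups, and each $G_j$ has meridian $\mu=a$.

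The element $\theta=\lambda_j$ is central in $G_j$, and it equals $\mu^{18}\lambda_j$. The quotient of $G_j$ by this element is cyclic, because $18$-surgery on $J$ is a lens space. Therefore $G_j$ is abelian, and so it is generated by $a$. Since $\ell(a)=1$, we conclude that $\pi_1(P_n)=\langle a\rangle=\ZZ_2$.

An exceptional sphere meets each copy of $N_0$ in a disk bounded by $\lambda$. Replace these disks with Seifert surfaces of $J$. Pushing off in the $\theta$-direction shows that the self-intersection is unchanged. The class $\ell$ vanishes on a Seifert surface, and hence on the resulting closed surface.
\end{proof}

The next theorem contains the main step.

\begin{thm}\label{construction}
Let $M_0,\dots,M_r$ be blocks, with $\pi_1(M_i)=\ZZ_2$ for $i\ge1$. Suppose that $\beta=\sum c_1^2(M_i)>0$, and let $1\le k\le r$. Then there are closed oriented smooth $4$-manifolds $Z_n$, $n\ge1$, such that:
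\begin{itemize}
\item[1.] $\pi_1(Z_n)=\pi_1(M_0)$, $\chi_h(Z_n)=\sum\chi_h(M_i)$ and $c_1^2(Z_n)=\beta-2k$.
\item[2.] $Z_n$ is irreducible.
\item[3.] ${\mathcal Y}(Z_n)\le-4\pi\sqrt{2\beta}$. If $6k>\beta$, then $Z_n$ admits no quasi-non-singular solution of the normalized Ricci flow.
\item[4.] If $\pi_1(M_0)=\ZZ_2$, the $Z_n$ are pairwise non-diffeomorphic, and they have odd intersection forms and non-spin universal covers.
\end{itemize}
\end{thm}

\begin{proof}
For $i=1,\dots,r$, join $M_{i-1}$ to $M_i$ by the circle sum of Lemma \ref{torus}. We perform it inside neighborhoods of the second projective plane of $M_{i-1}$ and the first projective plane of $M_i$. Blow up twice at each of the first $k$ junctions. The resulting manifold $Z_0$ contains $k$ disjoint copies of $P$, with tori $T_1,\dots,T_k$. We define $Z_n$ by replacing each copy of $P$ with $P_n$.

The loops used in the circle sums have order two, so $\pi_1(Z_0)=\pi_1(M_0)$. Lemma \ref{group} and van Kampen's theorem give $\pi_1(Z_n)=\pi_1(Z_0)$. Knot surgery preserves $\chi$ and $\tau$. This proves the first assertion.

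We next list the basic structures. Let $\pm K_i$ be the basic classes of $M_i$. Let $E_1,\dots,E_{2k}\in H^2(Z_0;\ZZ_\ell)$ be dual to the exceptional spheres, with a lift of each sphere chosen. The classes $K_i$ and $E_j$ are mutually orthogonal, and $E_j^2=-1$. By Lemmas \ref{blowup}, \ref{circle} and \ref{kahler}, the basic classes of $Z_0$ are exactly
\begin{equation}\label{classes}
c(\delta,\epsilon)=\sum_{i=0}^r\delta_iK_i+\sum_{j=1}^{2k}\epsilon_jE_j,\qquad\delta_i,\epsilon_j\in\{\pm1\}.
\end{equation}
Each of them comes from a unique basic structure $\fs(\delta,\epsilon)$, of degree $2^{r+1}$. By Proposition \ref{knot}, $Z_n$ has the same list of basic structures and classes, and
\begin{equation}\label{degrees}
\deg\big(Z_n,\fs(\delta,\epsilon)\big)=2^{r+1}\,3^{\,n\nu(\delta,\epsilon)} .
\end{equation}
Here $\nu(\delta,\epsilon)$ is the number of tori $T_i$ along which $\fs(\delta,\epsilon)$ restricts to $\ft_3$.

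Changing a single sign $\epsilon_j$ changes the Real structure by $\pm E_j$. The $j$-th exceptional sphere meets one of the tori in a point and misses the others. On that torus, $E_j$ restricts to the dual of a point, which is the non-zero element of $H^2(T^2;\ZZ_\ell)=\ZZ_2$. Consequently
\begin{equation}\label{flip}
\text{changing a single sign $\epsilon_j$ changes $\nu(\delta,\epsilon)$ by $\pm1$.}
\end{equation}

To prove irreducibility, suppose that $Z_n=A\#B$. The fundamental group is finite, so we may assume that $B$ is simply connected. We must show that $b_2(B)=0$. Suppose not. Since $Z_n$ has basic structures, Lemma \ref{blowup} shows that $B$ is negative definite. By Donaldson's theorem \cite{don}, $H^2(B;\ZZ)$ has an orthogonal basis of classes of square $-1$. Let $e$ be one of them, regarded as a class in $H^2(Z_n;\RR_\ell)$. The characteristic vectors of square $-b_2(B)$ are those with all coefficients $\pm1$. Lemma \ref{blowup} therefore implies:
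\begin{itemize}
\item[(a)] $c\cdot e=\pm1$ for every basic class $c$ of $Z_n$;
\item[(b)] there are two basic structures of equal degree whose classes differ by $2e$.
\end{itemize}
By (b) and (\ref{classes}),
\[
e=\sum_{i\in I}\delta_iK_i+\sum_{j\in I'}\epsilon_jE_j
\]
for some signs and some index sets $I,I'$, where $K_i^2>0$ for $i\in I$. As $e^2=-1$, the set $I'$ is not empty. Applying (a) to $c(\delta,-\epsilon)$ gives
\[
\sum_{i\in I}K_i^2+|I'|=1 .
\]
Hence $I$ is empty and $|I'|=1$. The two structures in (b) thus differ in a single sign $\epsilon_j$. By (\ref{degrees}) and (\ref{flip}), the ratio of their degrees is $3^{\pm n}$. This contradiction proves the second assertion.

The third assertion is Corollary \ref{obstruction}, with $K=\sum K_i$ and $E=\sum E_j$.

Finally, let $\pi_1(M_0)=\ZZ_2$. The parity statements follow from the surface in Lemma \ref{group}, which lifts to the universal cover. Each block has $c_1^2\ge 0$, but we make no assumption on its signature, so we consider both orientations. By (\ref{flip}) the signs can be chosen with $\nu=k$. The largest degree on $Z_n$ is therefore $2^{r+1}3^{nk}$. Since $\ell$ is unique, this number is invariant under orientation-preserving diffeomorphisms. If $\tau(Z_n)\neq0$, as in all our applications, there are no other diffeomorphisms. If $\tau(Z_n)=0$, each diffeomorphism type occurs at most twice, and we pass to a subsequence.
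\end{proof}

\begin{proof}[Proof of Theorem \ref{main-B}]
Let $0<y\le2x$. Let $m\ge2$ be the smallest integer with $2\beta_m>3y$, and let $\kappa\in\{0,1\}$ have the parity of $y$. Put
\[
\beta=\beta_m+\kappa,\qquad k=\tfrac12(\beta-y).
\]
Then $k$ is a positive integer, and $6k=3\beta-3y>\beta$.

Since $\beta_m=48m^3+O(m^2)$ and $x_m=\frac{15}2m^3+O(m^2)$, we have
\[
\beta_m=\tfrac32\,y+O(y^{2/3}),\qquad x_m=\tfrac{15}{64}\,y+O(y^{2/3}),\qquad k=\tfrac14\,y+O(y^{2/3}),
\]
with absolute implied constants. It follows that
\[
x_m+\kappa+k=\tfrac{31}{64}\,y+O(y^{2/3})\le\tfrac{31}{32}\,x+O(x^{2/3}).
\]
The right-hand side is at most $x$ as soon as $x\ge x_0$, where $x_0$ does not depend on $y$.

We apply Theorem \ref{construction} to the blocks of Proposition \ref{blocks}. We take one copy of $V_m$, $\kappa$ copies of $V''$, and $x-x_m-2\kappa$ copies of $V'$. The last number is at least $k-\kappa\ge0$, and $r=x-x_m-\kappa\ge k$.

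The resulting manifolds $Z_n$ have $(\chi_h,c_1^2)=(x,y)$. Hence
\[
\tau=y-8x<0,\qquad b^+=2x-1,\qquad b^-=10x-y-1,
\]
and $2\chi-3|\tau|=y$. Their intersection forms are odd and indefinite, so Theorem \ref{hk} identifies their homeomorphism type. The remaining properties are given by Theorem \ref{construction}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-A}]
Let $Z_{x,n}$ be the manifolds of Theorem \ref{main-B} with $y=2x-3$, and let $H_x$ be the manifold of Proposition \ref{horikawa}. They are homeomorphic by Theorem \ref{hk}. Only $H_x$ admits an Einstein metric, so it is not diffeomorphic to any $Z_{x,n}$.
\end{proof}

\section{Related results}\label{related}

The first block in Theorem \ref{construction} may have a larger fundamental group. This gives irreducible examples for all symmetric groups $\mathfrak S_p$ with $p\ge2$, all dihedral groups, and all cyclic groups of order $4p+2$.

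\begin{main}\label{main-C}
Let $\Gamma=G\rtimes\ZZ_2$ be a finite group. Then there is an irreducible closed oriented smooth $4$-manifold with fundamental group $\Gamma$ which satisfies $2\chi>3|\tau|$ and ${\mathcal Y}<0$, and which admits no Einstein metric and no quasi-non-singular solution of the normalized Ricci flow.
\end{main}

\begin{proof}
We build a block with group $\Gamma$ by a real form of the Godeaux-Serre construction \cite{ser}. Let $\Gamma$ act on $\CC[\Gamma]^4$ by left translation, followed by complex conjugation for the elements outside $G$. Let $\mathbb P$ be the associated projective space. The points of $\mathbb P$ with non-trivial stabilizer in $G$ form a subvariety of codimension at least $4$.

The generator of $\ZZ_2$ acts anti-holomorphically on $\mathbb P$, with Zariski dense fixed set. It makes $\mathbb P/G$ a real projective variety, with real points in the image of the free locus. Embed $\mathbb P/G$ by real invariant forms. A generic real linear section of dimension three is smooth and lies in the image of the free locus. We choose such a section $W$ close to one which passes transversally through a smooth real point. Then $W$ has real points, and we pick two of them.

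Choose $f_0$ and a positive form $f$ of degree $2m$ as in Proposition \ref{blocks}, so that $X=W\cap\{f=0\}$ is smooth. Conjugation $\iota$ acts freely on $X$. Near the two chosen points $X$ has the form (\ref{node}), which provides the invariant spheres. The preimage of $X$ in $\mathbb P$ is a smooth complete intersection surface. It is simply connected and $\Gamma$ acts freely on it, so $\pi_1(X/\iota)=\Gamma$.

For large $m$, the canonical bundle of $X$ is ample and $c_1^2(X)\ge8$. Moreover
\[
\chi_h(X)=\chi({\mathcal O}_W)-\chi({\mathcal O}_W(-2m))
\]
is a rational polynomial in $m$ without constant term. It is therefore even when $m$ is sufficiently divisible. For such $m$, the quotient $M_0=X/\iota$ is a block with $\beta=c_1^2(M_0)\ge4$.

Choose $k$ with $\beta-2k\in\{1,2\}$. Then $k\ge1$ and $6k\ge3\beta-6>\beta$. Apply Theorem \ref{construction} to $M_0$ and $k$ copies of $V'$. The resulting manifolds have $\tau=c_1^2-8\chi_h<0$, so that $2\chi-3|\tau|=\beta-2k>0$.
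\end{proof}

\noindent{\bf Remark.} The double cover is essential to the argument, and we make no claim that the universal covers of our examples are irreducible. The method gives no examples which are simply connected, or whose fundamental group has odd order.

\end{document}
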